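# CHARACTERISTIC CYCLES OF LAUMON SHEAVES WITH ARBITRARY RAMIFICATION

Claude

*Autonomous unpublished manuscript*

**Résumé.** Nous étendons la formule donnant le cycle caractéristique d'une puissance symétrique à tous les faisceaux cohérents de torsion, puis au rang supérieur, sans hypothèse sur la ramification.

**Abstract.** The characteristic cycle of a symmetric power of an étale sheaf on a curve was computed by Orgogozo–Riou and by Sawin. We extend their formula from effective divisors to all torsion coherent sheaves, and then, for irreducible sheaves, to the higher ranks of Laumon's construction. The ramification may be arbitrarily wild. For a ramified irreducible local system, the construction ends in an automorphic sheaf whose level is the Artin conductor and whose characteristic cycle is the scheme-theoretic nilpotent cone of that level.

**Contents.** Introduction. 1. Torsion sheaves. 2. Higher rank. 3. Extension by zero and Fourier transform. 4. The nilpotent cone of level Δ. Appendix A. Characteristic cycles: reminders. Appendix B. Higgs fields: reminders.

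## Introduction

**0.1.** Let $X$ be a connected smooth projective curve of genus $g$ over an algebraically closed field $k$. Let $\mathcal F$ be a $\overline{\mathbf Q}_\ell$-complex on $X$ of generic rank $r\ge1$ such that $\mathcal F[1]$ is perverse, for instance a sheaf without punctual sections. The theory of [Beilinson 2016] and [Saito 2017b] gives
$$CC(\mathcal F[1])=r[X]+\sum_x a_x[T_x^*X],\qquad a_x=r-\chi(\mathcal F_x)+\mathrm{Sw}_x\mathcal F.$$
We put $\Delta=\sum a_x x$ and regard this cycle as a curve $\Sigma$, usually non-reduced, on the surface $S=T^*X$.

On the symmetric power $X^{\langle n\rangle}$ one has
$$CC(\mathcal F^{\langle n\rangle}[n])=\sum_{D_0,\underline e}\ \prod_x\binom{a_x}{m_x}\prod_i\binom ri^{e_i}\ \tau^\star_{D_0,\underline e}.\tag{0.1.1}$$
Here $D_0=\sum m_xx$. The cycle $\tau^\star_{D_0,\underline e}$ is the closure of the set of pairs $(D,\omega)$, where $D=D_0+\sum iD_i$ with $D_i$ general of degree $e_i$, and $\omega\in H^0(\Omega_X|_D)$ vanishes on $\sum D_i$. For tame sheaves with finite coefficients this is [Orgogozo–Riou 2023, 1.5.1]. The theorem [Sawin 2021, 2.10] allows wild ramification and arbitrary Schur functors.

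A divisor can be viewed as a cyclic torsion sheaf, or as a line bundle with a section. We first remove the cyclicity. Write $\mathrm{Coh}^n(Y)$ for the stack of coherent sheaves of length $n$ on $Y$. The complex $\mathcal F^{\langle n\rangle}$ is a smooth pull-back of Laumon's sheaf $\mathcal L^n$ on $\mathrm{Coh}^n(X)$, and we prove (1.1.3)
$$CC(\mathcal L^n)=[\mathrm{Coh}^n(\Sigma)].$$
The lisse case in characteristic zero goes back to [Laumon 1987]. Our proof starts from Sawin's theorem and determines the components that the symmetric power does not see. For this it uses torus localization, as in [Evens–Mirković 1999].

**0.2.** We then remove the restriction to rank one. Suppose that $k$ has characteristic $p>0$ and that $\mathcal F[1]$ is irreducible. Starting from $\mathcal L^n$, Laumon's Fourier transforms produce complexes $\mathcal W_m$ on the stacks of rank $m$ coherent sheaves with a section. On line bundles, $\mathcal W_1$ is $\mathcal F^{\langle n\rangle}[n]$.

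Our main theorem (2.1.3) computes $CC(\mathcal W_m)$ for all $m\le r$, over the sheaves with sufficiently large slopes. One moves $\Sigma$ in its linear system, transports the stack of finite length sheaves on the new curve by Legendre transforms, and specializes back.

When $\mathcal F$ is ramified and $m=r$, the answer has a closed form and the condition on slopes disappears (4.1). The complex $\mathcal W_r$ descends to a perverse sheaf $\mathcal A$ on the stack of bundles with a $\Gamma_1(\Delta)$-structure. It is an eigenobject for the standard Hecke functor, and
$$CC(\mathcal A)=[\mathrm{Nilp}_{r,\Delta}].$$
There is no condition on $g$, $r$, $p$ or the Swan conductors.

The unramified analogue in characteristic zero is due to [Beilinson–Drinfeld] for opers and to [Gaitsgory–Raskin 2024] for groups with connected centre. A rank two computation on $\mathbf P^1$ is in [Sawin 2021]. Eigensheaves have been constructed for certain tame unipotent monodromies ([Drinfeld 1987], [Heinloth 2004], [OpenAI 2026]) and for certain rigid local systems (see [Kamgarpour–Yi 2020]).

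**0.3.** The difficulty is that each Fourier transform is preceded by an extension by zero, for which there is no general formula in characteristic $p$. We control it by a higher rank form (2.3.1) of Deligne's argument for the acyclicity of the Abel–Jacobi map, as presented in [Orgogozo–Riou 2023, §2].

The charts, the averaging functors and the argument for the Hecke property come from [FGV 2002]. For unramified $\mathcal F$, the cleanness proved in 3.3 is due to [FGV 2002] and [Gaitsgory 2004]. Our proof uses instead the observation of [Nadler–Yun 2019] that Hecke transforms of sheaves with nilpotent singular support are lisse along the curve. We rely on the direct image formula of [Abe 2022], recalled in A.2. We do not treat reducible $\mathcal F$ in higher rank, nor do we optimize the bound on slopes in 2.1.3.

**Conventions.** Functors are derived and Tate twists are omitted. We write $\Omega=\Omega_X$, $\pi:S\to X$, $L=\Omega^r(\Delta)$ and $\nu=\deg L$. Let $\xi$ be the tautological section of $\pi^*\Omega$ and $\delta$ the canonical section of $\mathcal O(\Delta)$, so that $\Sigma$ has equation $\delta\xi^r=0$. For a substack $Z\subset T^*\mathcal Y$ of dimension at most $\dim\mathcal Y$, the cycle $[Z]$ is the sum of its components of that dimension, with their multiplicities.

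## 1. Torsion sheaves

### 1.1. Statements.

**1.1.1.** The stack $\mathcal C^n=\mathrm{Coh}^n(X)$ is smooth of dimension $0$, and $T^*\mathcal C^n=\mathrm{Coh}^n(S)$ (B.1). Let $\tilde{\mathcal C}^n$ classify torsion sheaves with a composition series. The forgetful map $\alpha:\tilde{\mathcal C}^n\to\mathcal C^n$ is proper and small, and the support map $\beta:\tilde{\mathcal C}^n\to X^n$ is smooth [Laumon 1987]. Hence $\mathcal I^n=(\alpha,\beta)_*\overline{\mathbf Q}_\ell$ is the intersection complex of $\mathcal C^n\times_{X^{\langle n\rangle}}X^n$, and is $\mathfrak S_n$-equivariant.

For a representation $\theta$ of $\mathfrak S_n$, put
$$\mathcal L_\theta=\big(\mathrm{pr}_{1*}(\mathcal I^n\otimes\mathcal F^{\boxtimes n})\otimes\theta\big)^{\mathfrak S_n}=(\alpha_*\beta^*\mathcal F^{\boxtimes n}\otimes\theta)^{\mathfrak S_n}.$$
For trivial $\theta$ we write $\mathcal L^n$. The map $D\mapsto\mathcal O(D)/\mathcal O$ from $X^{\langle n\rangle}$ to $\mathcal C^n$ is smooth. Its image consists of the cyclic sheaves, and it pulls $\mathcal L^n$ back to $\mathcal F^{\langle n\rangle}$.

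**1.1.2. Definition.** *Let $\mathcal N^n\subset\mathrm{Coh}^n(S)$ be the closed set of sheaves supported on $|\Sigma|$. Such a sheaf is* standard *if it equals $\bigoplus\mathcal O_{Z_i}$, where the $Z_i$ are curvilinear subschemes transverse to $|\Sigma|$ at distinct smooth points. We write $n_i$ for the length of $Z_i$ and $b_i$ for the multiplicity of $\Sigma$ at its support.*

**1.1.3. Theorem.** *The set $\mathcal N^n$ has pure dimension $0$, and a general point $Q$ of each component is standard. The singular support of $\mathcal L_\theta$ lies in $\mathcal N^n$, and the multiplicity of $CC(\mathcal L_\theta)$ at $Q$ is*
$$\dim\Big(\theta\otimes\mathrm{sgn}\otimes\bigotimes_i(\overline{\mathbf Q}_\ell^{\,b_i})^{\otimes n_i}\Big)^{\prod\mathfrak S_{n_i}}.\tag{1.1.3.1}$$
*For trivial $\theta$ this is $\prod\binom{b_i}{n_i}$, and $CC(\mathcal L^n)=[\mathrm{Coh}^n(\Sigma)]$.*

Theorem 2.10 of [Sawin 2021], with $K=\mathcal F[1]$ and $\rho=\theta\otimes\mathrm{sgn}$, is formula (1.1.3.1) for those $Q$ that are cyclic over $\mathcal O_X$.

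### 1.2. Induction and restriction.

For $n=a+b$, the stack of extensions $0\to\mathcal T'\to\mathcal T\to\mathcal T''\to0$ has maps $\mathrm{tot}$ to $\mathcal C^n$ and $\mathrm{gr}$ to $\mathcal C^a\times\mathcal C^b$. For lisse $\mathcal F$, the following properties are due to Laumon.

**1.2.1. Lemma.**

(i) *$\mathcal L_\theta$ is perverse. If $\mathcal F[1]$ is irreducible, so is $\mathcal L^n$.*

(ii) *$\mathcal L^n$ is a direct summand of $\mathrm{tot}_*\mathrm{gr}^*(\mathcal L^a\boxtimes\mathcal L^b)$.*

(iii) *If $\theta|_{\mathfrak S_a\times\mathfrak S_b}=\bigoplus\theta'\boxtimes\theta''$, then $\mathrm{gr}_!\mathrm{tot}^*\mathcal L_\theta\simeq\bigoplus\mathcal L_{\theta'}\boxtimes\mathcal L_{\theta''}$.*

*Proof.* (i) Stratifying by relative position shows that the fibres of $\tilde{\mathcal C}^n\times_{\mathcal C^n}\tilde{\mathcal C}^n\to X^n$ have dimension $-n$. If $\mathcal G$ is a sheaf on $X^n$ with support of dimension $e$, the support of $R^i\alpha_*\beta^*\mathcal G$ therefore has dimension at most $e-n-i$. So $\alpha_*\beta^*[-n]$ is right t-exact, and by duality it is t-exact.

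If $\mathcal F[1]$ is irreducible, then $\mathcal F$ and its dual, suitably shifted, are sheaves. By smallness, $\alpha_*\beta^*\mathcal F^{\boxtimes n}$ is the intermediate extension of its restriction to any dense open substack. Generically $\mathcal L^n$ is a local system that pulls back to $\mathcal F^{\boxtimes n}$, which is irreducible.

(ii) The second complex is the $\mathfrak S_a\times\mathfrak S_b$-invariant part of $\alpha_*\beta^*\mathcal F^{\boxtimes n}$.

(iii) Stratify the composition series of $\mathcal T$ by the set of $a$ indices at which its intersection with $\mathcal T'$ jumps. Each stratum is an iterated vector bundle stack of relative dimension $0$ over $\tilde{\mathcal C}^a\times\tilde{\mathcal C}^b$. Thus $\mathrm{gr}_!\mathrm{tot}^*\mathcal I^n$ is perverse, with one constituent $\mathcal I^a\boxtimes\mathcal I^b$ for each subset.

These constituents have distinct supports, and $\mathfrak S_n$ permutes them transitively. The socle is stable under $\mathfrak S_n$, so the complex is semisimple. It is therefore induced from $\mathcal I^a\boxtimes\mathcal I^b$. The equivariant structure of the latter is the natural one, as one checks on multiplicity-free sheaves. Frobenius reciprocity gives (iii). ∎

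### 1.3. Proof of Theorem 1.1.3.

**1.3.1.** *The components.* Write $Q\in\mathcal N^n$ as $Q_0\oplus\bigoplus_{x\in|\Delta|}Q_x$, with $Q_x$ over $x$ and $Q_0$ over $X-|\Delta|$. A local coordinate $z$ at $x$ acts nilpotently on $Q_x$, and $\xi$ acts nilpotently on $Q_0$. Stratify $\mathcal N^n$ by these Jordan types.

Étale locally, each stratum is open in a product of stacks $[\mathfrak z/\mathfrak z^\times]$, where $\mathfrak z$ is the commutant of a nilpotent matrix. So it is smooth of dimension $0$. A general element of $\mathfrak z$ is invertible and has as many distinct eigenvalues as there are Jordan blocks. Its generalized eigenspaces are then single blocks, which means that $Q$ is standard.

The inclusion $SS(\mathcal L_\theta)\subset\mathcal N^n$ follows from A.2 and B.1, applied to $\alpha_*\beta^*\mathcal F^{\boxtimes n}$.

**1.3.2.** *The multiplicities.* Let $m_\theta(Q)$ be the multiplicity of $CC(\mathcal L_\theta)$ at $Q$. If $Q$ is not cyclic over $\mathcal O_X$, we shall find a non-trivial decomposition $Q=Q'\oplus Q''$ with
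$$m_\theta(Q)=\sum m_{\theta'}(Q')\,m_{\theta''}(Q'').\tag{1.3.2.1}$$
The numbers (1.1.3.1) obey the same rule, so induction and Sawin's theorem will give the formula.

Where $\mathcal T'$ and $\mathcal T''$ have disjoint supports, $\mathrm{gr}$ is an isomorphism and $\mathrm{tot}$ is étale. So (1.3.2.1) follows from 1.2.1(iii) if $Q$ meets two fibres of $\pi$.

Otherwise $Q=Q_x$ for some $x\in|\Delta|$, and $z$ acts by a nilpotent matrix $e=e'\oplus e''$ whose type $\mu$ has at least two parts. The component is the closure of the conormal bundle to the orbit of $e$.

Let $\mathbf G_m\subset GL_n$ scale the first summand, and choose a stable complement $W=W^-\oplus W^0\oplus W^+$ to $[\mathfrak{gl}_n,e]$. Choose an affine neighbourhood of $nx$ in $X^{\langle n\rangle}$ on which $z$ induces an étale map to $(\mathbf A^1)^{\langle n\rangle}$. Let $Y$ be the base change of $e+W$ along that map. The map $Y\to\mathcal C^n$ is $\mathbf G_m$-invariant and smooth at $e$. Near $e$ our component pulls back to $T_e^*Y$.

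Let $y$ act on the Jordan blocks of $e$ by distinct nonzero scalars, and put $f=\mathrm{tr}(y\,\cdot)$. This function on $Y$ is invariant, and $df_e$ is the commuting pair $(e,y)$.

This pair lies on no other component of $\mathcal N^n$. Indeed, since $y$ is invertible, such a component would lie over $x$, say with Jordan type $\eta$. Specialization of nilpotent orbits gives $\mu\le\eta$. The multiplicities of the eigenvalues of $y$ are sums of parts of $\eta$, which gives $\mu\ge\eta$. The Milnor formula therefore yields
$$m_\theta(Q)=|\operatorname{dimtot}\Phi_f(\mathcal L_\theta)_e|.$$

The attractor in $Y$ is $Y^0\times W^+$, where $Y^0$ is the fixed locus. Hyperbolic localization is restriction to the attractor followed by $!$-direct image to $Y^0$. For equivariant complexes on an affine scheme it commutes with nearby cycles [Richarz 2019, Theorem 3.3], hence with $\Phi_f$.

The support of $\Phi_f(\mathcal L_\theta)$ is stable under $\mathbf G_m$, and no point of it other than $e$ is near $e$. So it meets $\{e\}\times W^+$ at most in $e$, and localization does not change the stalk there.

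On the other hand, near $e\in Y^0$, the bundle $Y^0\times W^+$ maps linearly onto the stack of extensions, with affine spaces as fibres. By 1.2.1(iii), the localization of $\mathcal L_\theta$ is therefore a shift of $\bigoplus\mathcal L_{\theta'}\boxtimes\mathcal L_{\theta''}$. The Milnor formula on $Y^0$ now gives (1.3.2.1), since all multiplicities are non-negative.

**1.3.3.** *The fundamental cycle.* The map $\mathrm{Hilb}^n(S)\to\mathrm{Coh}^n(S)$ is smooth, and its image contains the standard sheaves. Near $Z_i$ choose coordinates $(z_1,z_2)$ with $\Sigma=\{z_2^{b_i}=0\}$. A deformation of $Z_i$ is given by a monic polynomial $F(z_2)$ of degree $n_i$ and the class of $z_1$ modulo $F$. It lies in $\Sigma$ exactly when $F$ divides $z_2^{b_i}$.

This condition defines a fibre of the multiplication map on monic polynomials of degrees $n_i$ and $b_i-n_i$. That map is finite and flat of degree $\binom{b_i}{n_i}$. Hence $\mathrm{Coh}^n(\Sigma)$ has multiplicity $\prod\binom{b_i}{n_i}$ at $Q$. (Hilbert schemes of non-reduced curves are studied in [Luan 2022].) ∎

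## 2. Higher rank

From now on $k$ has characteristic $p>0$, and $\mathcal F$ is the middle extension of an irreducible local system $E$ on $U=X-|\Delta|$. Put $m_0=r$ if $\Delta\ne0$, and $m_0=r-1$ if $\Delta=0$.

### 2.1. Statements.

**2.1.1.** We recall Laumon's construction [FGV 2002, §3]. Let $\mathrm{Coh}_m$ be the stack of coherent sheaves $\mathcal M$ of rank $m$ on $X$. We index its components by $n=\deg\mathcal M-m(m-1)(g-1)$.

Over it, let $\mathcal E_m$ classify maps $s:\Omega^{m-1}\to\mathcal M$, and let $\mathcal E_m^\vee$ classify extensions
$$\epsilon:\quad0\to\Omega^m\to\mathcal M'\to\mathcal M\to0.$$
Let $j:\mathcal E_m^\circ\hookrightarrow\mathcal E_m$ be the locus where $s$ is injective, so that $\mathcal E^\circ_{m+1}=\mathcal E_m^\vee$. Define $\mathcal W_1$ on $\mathcal E_0^\vee$ as the pull-back of $\mathcal L^n[n]$, and put
$$\mathcal W_{m+1}=\mathrm{pr}_{2!}\big(\mathrm{pr}_1^*j_!\mathcal W_m\otimes\mathrm{AS}\langle s,\epsilon\rangle\big)[\chi(\mathcal M\otimes\Omega^{1-m})].$$
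Here $\mathrm{AS}$ is a fixed non-trivial Artin–Schreier sheaf, and the pairing is Serre duality.

Call $\mathcal M$ *$N$-positive* if all its nonzero locally free quotients have slope at least $N$. This is an open condition. It passes to quotients, and to sheaves of the same rank containing $\mathcal M$.

For large $N$, the stacks $\mathcal E_m$ and $\mathcal E_m^\vee$ are dual vector bundles over the $N$-positive locus. There $\mathcal W_{m+1}$ is the Fourier transform of $j_!\mathcal W_m$. There is also a Legendre isomorphism $\mathrm{Leg}:T^*\mathcal E_m\simeq T^*\mathcal E_m^\vee$, characterized by the identity $\mathrm{Leg}(\omega)-\omega=d\langle s,\epsilon\rangle$ on the fibre product.

**2.1.2. Lemma.** *There is $c\in H^0(X,L)$ such that the curve $\delta\xi^r+c=0$ contains no complete curve of degree at most $m_0$ over $X$.*

*Proof.* Suppose $\Delta=0$. If $r=1$ there is nothing to prove. Otherwise $g\ge2$, and we take $c$ with a simple zero. The curve is then integral by Eisenstein's criterion.

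Suppose $\Delta\neq0$. If $c$ does not vanish at some $x\in|\Delta|$, the curve misses $T_x^*X$, so it contains no complete curve. It therefore suffices to show $\nu\ge2g$. For $g=0$ we have $\nu=\dim H^1(X,\mathcal F)\ge0$.

For $g\geq1$ the inequality could fail only if $\deg\Delta=1$ and either $r=1$ or $g=1$. Then $E$ is tame, and its only non-trivial local monodromy is a pseudo-reflection that is a product of $g$ commutators. This excludes $r=1$. If $g=1$, the monodromy group is topologically generated by two matrices $a,b$ with $ab-ba$ of rank one. They preserve a line or a hyperplane (see 2.2.3), contrary to irreducibility. ∎

Fix such a $c$. Put $\sigma_\lambda=\delta\xi^r+\lambda^rc$ and $\Sigma_\lambda=\{\sigma_\lambda=0\}$. Let $\Lambda_1\subset T^*\mathcal E_0^\vee$ be the pull-back of $\mathrm{Coh}^n(\Sigma_1)\subset T^*\mathcal C^n$. Regarding $\Lambda_m\subset T^*\mathcal E_m^\circ$ as locally closed in $T^*\mathcal E_m$, put
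$$\Lambda_{m+1}=\mathrm{Leg}(\Lambda_m).$$
For a cycle $\Lambda$ on a cotangent bundle, $\lim\Lambda$ denotes the specialization at $\lambda=0$ of its dilates $\lambda\Lambda$.

**2.1.3. Theorem.** *There is an integer $N$, independent of $n$, with the following property. Let $1\le m\le m_0+1$. On the part of $\mathcal E_m^\circ$ where $\mathcal M/s$ is $N$-positive, $\mathcal W_m$ is perverse, and is irreducible or zero for each $n$. Moreover $\Lambda_m$ is closed there, and*
$$CC(\mathcal W_m)=\lim\,[\Lambda_m].$$

Consider first $m=1$. A closed subvariety of a vector bundle has a non-empty limit of the same dimension, so $\dim\mathrm{Coh}^n(\Sigma_1)\le0$. Next, the family $\mathrm{Hilb}^n(\Sigma_\lambda)$ is cut out by $n$ equations in $\mathrm{Hilb}^n(S)\times\mathbf A^1$, and its special fibre has dimension $n$. It is therefore flat along that fibre. By 1.1.3,
$$\lim[\mathrm{Coh}^n(\Sigma_1)]=[\mathrm{Coh}^n(\Sigma)]=CC(\mathcal L^n).$$
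With 1.2.1(i), this proves the case $m=1$.

The passage from $m$ to $m+1$ occupies the rest of §2 and §3. We fix $1\le m\le m_0$, and enlarge $N$ finitely many times.

### 2.2. Covectors as pencils.

**2.2.1.** A *pencil* $P$ is a pair of maps of coherent sheaves $u:\mathcal M'\to\mathcal M$ and $v:\mathcal M'\to\mathcal M\otimes\Omega$. Pencils form an abelian category. Those with $u$ invertible are Higgs sheaves.

We call $P$ *$m$-framed* if $u$ is surjective and its kernel is identified with $\Omega^m$. The restriction of $v$ to this kernel is then a map $s:\Omega^{m-1}\to\mathcal M$.

To a pencil we attach the complex on $S$
$$K(P)=\big[\pi^*(\mathcal M'\otimes\Omega^{-1})\xrightarrow{\ \xi u-v\ }\pi^*\mathcal M\big],$$
in degrees $-1,0$, with kernel $J(P)$ and cokernel $Q(P)$. For a Higgs sheaf, $J=0$ and $Q$ is the spectral sheaf. For framed $P$, the map $\mathcal M\to\pi_*Q(P)$ is surjective and kills $s$. In that case we let $\mathrm{Sing}(P)\subset S$ be the closed set where $K(P)[-1]$ is not a line bundle.

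The tangent spaces of $\mathcal E_m^\vee$ and $\mathcal E_m$ are $\mathrm{Ext}^1(\mathcal M,\mathcal M')$ and $\mathrm{Ext}^1(\mathrm{Cone}(s),\mathcal M)$. Their duals are
$$\mathrm{Hom}(\mathcal M',\mathcal M\otimes\Omega)\quad\text{and}\quad\mathrm{Hom}(\mathcal M,\mathrm{Cone}(s)\otimes\Omega).$$
An element of the second group amounts to an extension $\mathcal M'$ together with a map $v$ extending $s$. So both cotangent stacks classify $m$-framed pencils with $\mathcal M$ of rank $m$.

If $s$ is injective, let $P^-$ be the quotient of $P$ by the subpencil formed by $\Omega^m$ and $s(\Omega^{m-1})$. It is $(m-1)$-framed, and $K(P^-)\simeq K(P)$. It represents the covector $P\in T^*\mathcal E_m^\circ$ as a covector on $\mathcal E_{m-1}^\vee$.

**2.2.2. Lemma.** *If $s$ is injective, then $\mathrm{Leg}(P^-)=P\in T^*\mathcal E_m^\vee$.*

*Proof.* A tangent vector to the fibre product is a deformation $(\tilde{\mathcal M},\tilde s,\tilde{\mathcal M}')$ over $k[\varepsilon]$. Its image in $T\mathcal E_m^\vee$ is the class $e'$ of
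$$0\to\varepsilon\mathcal M'\to\tilde{\mathcal M}'/\Omega^m\to\mathcal M\to0,$$
where $\Omega^m$ is the constant part of $\Omega^m[\varepsilon]$. The preimage of $\tilde s(\Omega^{m-1})$ is a subextension of $\Omega^{m-1}$ by $\varepsilon\Omega^m$. Its class in $H^1(\Omega)=k$ is the derivative of $\langle s,\epsilon\rangle$. The quotient extension is the image $e$ of the tangent vector in $T\mathcal E_m$.

The map $v$ respects these subobjects and is the identity on $\Omega^m$. Additivity of the trace gives $\mathrm{tr}(ve')=\mathrm{tr}(v^-e)+d\langle s,\epsilon\rangle$. ∎

Thus $\Lambda_m\subset T^*\mathcal E_m$ consists of the pencils that can be reduced $m$ times, ending in a pencil with $s=0$ whose torsion Higgs quotient is killed by $\sigma_1$.

**2.2.3.** Let $\mathcal D_t$ be the stack of maps $\Omega^{m-1}\to\mathcal T$ with $\mathcal T$ torsion of length $t$. It is smooth of dimension $t$, and its covectors are the $m$-framed pencils with $\mathcal M=\mathcal T$. Such pencils factor according to the support of $\mathcal T$.

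In an étale coordinate $z$ they are the almost commuting matrices of [Gan–Ginzburg 2006]. Let $H=H^0(\mathcal T)$, and let $\mathsf A$ be the action of $z$. Then $\mathcal M'$ is the cokernel of $(z-\mathsf A,\mathsf j):H[z]\to H[z]\oplus k[z]$ for some $\mathsf j\in H^\vee$. The map $v$ is given by $\mathsf B\in\mathrm{End}(H)$ and $\mathsf i\in H$, where $\mathsf i$ represents $s$, subject to
$$[\mathsf A,\mathsf B]+\mathsf{ij}=0.$$
The complex $K(P)$ is represented by free modules $H\to H\oplus k\oplus H\to H$ in degrees $-2,-1,0$. The maps are $(z-\mathsf A,\mathsf j,\xi-\mathsf B)$ and $(\xi-\mathsf B,-\mathsf i,\mathsf A-z)$. In particular $\mathrm{Sing}(P)$ is finite.

Every eigenvalue $y$ of $\mathsf B$ occurs either on a common eigenvector of $\mathsf A,\mathsf B$ killed by $\mathsf j$, or on a common eigencovector killing $\mathsf i$. Indeed, if $\mathsf j$ vanishes on $\ker(\mathsf B-y)$, this kernel is stable under $\mathsf A$. If not, pick $h$ in it with $\mathsf jh=1$. Then $\mathsf i=(\mathsf B-y)\mathsf Ah$, so $\mathrm{im}(\mathsf B-y)$ contains $\mathsf i$ and is stable under $\mathsf A$.

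**2.2.4. Lemma.** (i) *The closure $Z_t\subset T^*\mathcal D_t$ of the set of $P$ with $\mathrm{Sing}(P)\subset|\Sigma|$ has dimension at most $t$.*

(ii) *If $P$ is a framed torsion pencil and $K(P)$ has Tor-amplitude in $[-1,0]$, then $s=0$.*

*Proof.* (i) Separate the parts of $\mathcal T$ at the points of $\Delta$ from the rest. On the former, $\mathsf A$ is nilpotent. On the rest $\mathsf B$ is nilpotent, since by 2.2.3 each of its eigenvalues gives a singular point.

The group $GL(H)$ has finitely many orbits on pairs consisting of a nilpotent matrix and a vector [Achar–Henderson 2008]. The stabilizers are smooth, being open in affine spaces. Over each orbit, the equation of 2.2.3 defines its conormal bundle, up to sign. This bundle has dimension $\dim\mathrm{End}(H)+\dim H$, which gives (i).

(ii) By hypothesis $\mathsf j$ kills no common eigenvector. So $\mathsf i$ lies in a stable hyperplane. Restrict to this hyperplane and use induction. ∎

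**2.2.5. Lemma.** *Let $P\in T^*\mathcal E_m$ have a Higgs subpencil $\mathcal V$ of rank $m$ that is nilpotent modulo torsion. Then $\mathrm{Sing}(P)-|\Sigma|$ is finite. If it is empty, then $\mathrm{Supp}\,Q(\mathcal V)$ and $\mathrm{Sing}(P/\mathcal V)$ lie in $|\Sigma|$.*

*Proof.* Use the triangle $K(\mathcal V)\to K(P)\to K(P/\mathcal V)$. Outside $|\Sigma|$ the sheaf $Q(\mathcal V)$ has finite support, and $\mathrm{Sing}(P/\mathcal V)$ is finite. This proves the first assertion.

At a point outside $|\Sigma|\cup\mathrm{Sing}(P)$ we have an exact sequence
$$0\to J(P)\to J(P/\mathcal V)\to Q(\mathcal V)\to0.$$
It splits locally, because $J(P)$ is free, $Q(\mathcal V)$ has finite length and $S$ is a smooth surface. But $J(P/\mathcal V)$ embeds in a sheaf pulled back from $X$, so it has no nonzero subsheaf of finite length. Hence $Q(\mathcal V)$ vanishes at that point, and $K(P)\simeq K(P/\mathcal V)$ there. ∎

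### 2.3. Limits of covectors.

Call $P\in T^*\mathcal E_m$ *admissible* if, whenever it has an $N$-positive Higgs subpencil $\mathcal V$ of rank $m$, this subpencil is nilpotent modulo torsion and $\mathrm{Sing}(P)\subset|\Sigma|$.

**2.3.1. Proposition.** *For $N$ large, independently of $n$:*

(i) *no point of $\Lambda_m$ has an $N$-positive Higgs subpencil of rank $m$;*

(ii) *every point in the support of $\lim[\Lambda_m]$ is admissible.*

*Proof.* Fix a line bundle $G$ with $H^0(\Omega^{m-1-i}\otimes G)=0$ for $0\le i<r$. Truncating $\pi_*K(P)$ by the degree in $\xi$ gives
$$K_r(P)=\Big[\bigoplus_{0\le i<r}\mathcal M'\otimes\Omega^{-1-i}\longrightarrow\bigoplus_{0\le i\le r}\mathcal M\otimes\Omega^{-i}\Big].$$
Put $\Gamma(P)=\mathbf H^0(X,K_r(P)\otimes G)$. Multiplication defines a map
$$\sigma_\lambda:H^0(\mathcal M\otimes G\otimes L^{-1})\to\Gamma(P).\tag{2.3.1.1}$$
For a Higgs sheaf $(\mathcal V,\phi)$, we have $\Gamma(\mathcal V)=H^0(\mathcal V\otimes G)$, and this map is induced by $\sigma_\lambda(\phi)$.

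For any $m$-framed pencil, $\mathbf H^{-1}(K_r(P)\otimes G)=0$, because the leading coefficient of a cycle lies in $\ker u$. If $\mathcal M$ is $N$-positive, $\mathbf H^1$ vanishes too. So (2.3.1.1) is a map of vector bundles on the $N$-positive part of $T^*\mathcal E_m$.

A pencil $P\in\lambda\Lambda_m$, with $\lambda\ne0$, maps onto a torsion Higgs sheaf killed by $\sigma_\lambda$. Both terms of the kernel $P'$ are iterated extensions of some of $\mathcal O,\Omega,\dots,\Omega^m$, each occurring at most once. Hence the rank of (2.3.1.1) is at most $\dim\Gamma(P')$, which is bounded by a constant $C$ independent of $n$ and $N$. By semicontinuity, the same bound holds for $\sigma_0$ on the support of $\lim[\Lambda_m]$.

Let $(\mathcal V,\phi)$ be an $N$-positive Higgs subpencil of rank $m$ of one of these pencils. Since $P/\mathcal V$ is $m$-framed, $\Gamma(\mathcal V)$ injects into $\Gamma(P)$. So $\sigma_\lambda(\phi)$ has rank at most $C$ on $H^0(\mathcal V\otimes G\otimes L^{-1})$.

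Fix a divisor $D$ with $h^0(D)>C$. For large $N$, the sheaf $\mathcal V\otimes G\otimes L^{-1}(-D)$ is globally generated. If $\sigma_\lambda(\phi)$ sent one of its sections $w$ to a non-torsion section, it would be injective on $H^0(D)\,w$, which is impossible. So $\sigma_\lambda(\phi)$ vanishes modulo torsion.

For $\lambda=1$, this puts the spectral curve of $\mathcal V/\text{torsion}$ set-theoretically inside $\Sigma_1$, contrary to 2.1.2. This proves (i). For $\lambda=0$, it shows that $\phi$ is nilpotent modulo torsion.

By 2.2.5, it remains to exclude an isolated point $y\notin|\Sigma|$ of $\mathrm{Sing}(P)$. Realize $P$ as the special fibre of a pencil $P_R$ over $R=k[[\varpi]]$ whose generic fibre lies in $\lambda\Lambda_m$, with $0\neq\lambda\in\varpi R$. The local ring of $S_R$ at $y$ is regular of dimension $3$, and $\sigma_\lambda$ is a unit in it. So $K(P_R)[-1]$ is a line bundle on its punctured spectrum.

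Write $0\to J\to M'\to M\to Q\to0$ for the stalk at $y$ of the sequence defined by $K(P_R)$. The modules $M'$ and $M$ have depth at least $2$, being $R$-flat and pulled back from $X_R$. Hence $J$ has depth at least $2$. As it is invertible on the punctured spectrum, it is free.

It follows that $M'/J$ has depth at least $2$, and that $Q$ has depth at least $1$. Since $Q$ has finite length, it is zero. Therefore $y\notin\mathrm{Sing}(P)$. ∎

## 3. Extension by zero and Fourier transform

### 3.1. Homogeneous complexes.

Let $V\to B$ be a vector bundle of rank $d\ge1$ on a smooth stack. Write $i$ for the zero section and $\jmath:V^\times\to V$ for its complement. Let $\gamma:V^\times\to\mathbf P$ and $\rho:\mathbf P\to B$ be the projections, $\mathbf P$ being the bundle of lines. A covector is *horizontal* if it comes from $B$. (For the Fourier transform over a point, compare [Zhou 2024].)

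**3.1.1. Lemma.** *Let $\mathcal G$ be a complex on $\mathbf P$. Put $C=SS(\mathcal G)$ and $\mathcal H=\gamma^*\mathcal G[1]$.*

(i) *At points of the zero section, the covectors in $SS(\jmath_!\mathcal H)$ and $SS(\jmath_*\mathcal H)$ restrict to elements of $\rho_\circ C$. Also $SS(i^*\jmath_*\mathcal H)\subset\rho_\circ C$.*

(ii) *Suppose $\dim\rho_\circ C\le\dim B$, and $CC(\mathcal G)=\lim\Lambda$ for an effective cycle $\Lambda$ containing no horizontal covector. Then*
$$CC(\jmath_!\mathcal H)=\lim\gamma^\circ\Lambda,\qquad CC(\mathrm{Four}\,\jmath_!\mathcal H)=\lim\mathrm{Leg}(\gamma^\circ\Lambda).$$

(iii) *If $Z\subset T^*\mathbf P$ is closed and contains no horizontal covector, then $\gamma^\circ Z$ is closed in $T^*V$.*

*Proof.* We may assume that $B$ is a scheme and $V=B\times W$. Write covectors on $\mathbf P$ as $(\omega,l,\vartheta)$, with $\omega\in T^*B$ and $\vartheta\in l\otimes l^\perp$. Write covectors on $V$ as $(\omega,w,\eta)$, with $w\in W$ and $\eta\in W^\vee$. Through $\mathrm{Leg}$, use the same notation on $V^\vee$.

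Let $q_1,q_2$ be the projections to $\mathbf P$ of the bundles with fibres $l$ and $l^\perp$. Let $b_1,b_2$ be their projective maps to $V$ and $V^\vee$. There is a triangle
$$\jmath_!\mathcal H\to b_{1*}q_1^*\mathcal G[1]\to i_*\rho_*\mathcal G[1].$$
The Fourier transform of the middle term is $b_{2*}q_2^*\mathcal G[d-1]$. That of the last term is a shifted pull-back of $\rho_*\mathcal G$.

Both pairs $(q_a,b_a)$ induce the same correspondence on covectors:
$$(\omega,l,w\otimes\eta)\ \longleftarrow\ (\omega,l,w\in l,\eta\in l^\perp)\ \longrightarrow\ (\omega,w,\eta).$$
Taking $w=0$ gives (i) for $\jmath_!$. The rest of (i) follows from the Gysin triangle
$$\rho_*\mathcal G[-1]\to\rho_*\mathcal G[1]\to i^*\jmath_*\mathcal H.\tag{3.1.1.1}$$

Where $w\otimes\eta\neq0$, the left arrow is a $\mathbf G_m$-torsor and the right arrow is an immersion. So the correspondence sends $\Lambda$ to $\gamma^\circ\Lambda$ with the same multiplicities. The right arrow is proper, which gives (iii).

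The image of the horizontal part of $C$ lies in $\rho_\circ C\times\{w\otimes\eta=0\}$, of dimension at most $\dim V$. So A.3 applies to $b_1$ and $b_2$. It also applies to $\rho$, and gives $CC(\rho_*\mathcal G)=0$. The first triangle now yields (ii). ∎

### 3.2. Induction on the torsion.

Assume Theorem 2.1.3 for $\mathcal W_m$. In this subsection $\mathcal M$ and $\mathcal V$ are always $N$-positive.

**3.2.1.** Put $B_t=\mathcal D_t\times\mathrm{Bun}_m$. Let $V_t$ classify exact sequences
$$0\to\mathcal V\to\mathcal M\to\mathcal T\to0$$
together with $s:\Omega^{m-1}\to\mathcal M$, where $\mathcal V$ is locally free of rank $m$ and $\mathcal T$ has length $t$. Write $\bar s$ for the image of $s$ in $\mathcal T$. Then $V_t$ is a vector bundle over $B_t$, with fibre $\mathrm{Ext}^1(\mathrm{Cone}(\bar s),\mathcal V)$.

The map $V_t\to\mathcal E_m$ is smooth, since $\mathrm{Ext}^1(\mathcal V,\mathcal T)=0$. It factors through $[V_t/\mathbf G_m]$, because homotheties are induced by scalar automorphisms of $\mathcal V$.

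Let $\mathcal E^{<t}$ be the union of $\mathcal E_m^\circ$ and the open locus where the torsion of $\mathcal M$ has length less than $t$. Its preimage in $V_t$ is $V_t^\times$. The zero section covers $\mathcal E^{<t+1}-\mathcal E^{<t}$.

We need two facts about a covector $P$ on $\mathcal E_m$.

(a) Its pull-back to $V_t$ is horizontal exactly when the composite $\mathcal V\to\mathcal M\to\mathrm{Cone}(\bar s)\otimes\Omega$ vanishes. This says that $\mathcal V$ lifts to a Higgs subpencil of $P$. By additivity of the trace, the pull-back then comes from $(P/\mathcal V,\mathcal V)\in T^*B_t$.

(b) At a point $\mathcal M=\mathcal V\oplus\mathcal T$ of the zero section, the sheaves $u^{-1}\mathcal T$ and $\mathcal T$ form a framed subpencil $P_{\mathcal T}$ with Higgs quotient $\mathcal V$. The restriction of $P$ to $B_t$ is $(P_{\mathcal T},\mathcal V)$.

**3.2.2. Proposition.** (i) *All points of $SS(j_!\mathcal W_m)$ and $SS(j_*\mathcal W_m)$ are admissible.*

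(ii) *The restriction of $j_*\mathcal W_m$ to $B_t$ has singular support in $Z_t\times\mathrm{Nilp}_m$.*

(iii) *$\Lambda_m$ is closed in $T^*\mathcal E_m$, and $CC(j_!\mathcal W_m)=\lim[\Lambda_m]$.*

(iv) *$CC(\mathcal W_{m+1})=\lim[\Lambda_{m+1}]$.*

*Proof.* We prove (i) and (iii) over $\mathcal E^{<t}$ by induction on $t$. Since $\mathcal W_m$ is perverse, its singular support is the support of $\lim[\Lambda_m]$. So the case $t=0$ follows from 2.3.1(ii).

Assume them over $\mathcal E^{<t}$, and pull back to $\mathbf P(V_t)$. By (a), admissibility and 2.2.5, both extensions satisfy
$$\rho_\circ C\subset Z_t\times\mathrm{Nilp}_m.$$
This set has dimension at most $\dim B_t$, by 2.2.4(i) and B.2. By 2.3.1(i), the pull-back of $\Lambda_m$ contains no horizontal covector. Lemma 3.1.1 gives (ii), and gives (iii) over $\mathcal E^{<t+1}$.

By 3.1.1(i) and (b), a new point $P$ of either singular support is an extension of a nilpotent Higgs bundle by a torsion pencil singular only on $|\Sigma|$. Then $\mathrm{Sing}(P)\subset|\Sigma|$. Any Higgs subpencil of rank $m$ is generically isomorphic to that nilpotent quotient. So $P$ is admissible, and the induction is complete.

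For (iv), apply 3.1.1(ii) to the vector bundle $\mathcal E_m\to\mathrm{Coh}_m$. Homotheties are again induced by automorphisms, and $j_!\mathcal W_m$ vanishes on the zero section. As in (a), a covector is horizontal when $\mathcal M$ itself lifts to a Higgs subpencil. There are no such points in $\Lambda_m$.

By (i) and 2.2.5, the set $\rho_\circ C$ consists of Higgs sheaves supported on $|\Sigma|$. Such a sheaf is an extension of a nilpotent Higgs bundle $\mathcal V$ by some $Q_0\in\mathcal N^t$. The resolution $K(\mathcal V)$ shows that these extensions form a stack of dimension $0$. By 1.1.3 and B.2, we get $\dim\rho_\circ C\le m^2(g-1)=\dim\mathrm{Coh}_m$, as required. ∎

### 3.3. Cleanness.

To finish the induction it suffices to show that $j_!\mathcal W_m=j_*\mathcal W_m$ after enlarging $N$. This complex is then the intermediate extension, and the Fourier transform preserves perversity and irreducibility. We ignore shifts in this subsection.

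On each of $\mathcal E_m$, $\coprod\mathcal D_t$ and $\mathrm{Bun}_m$, define the averaging functor
$$\mathrm{Av}^d\mathcal G(\mathcal M)=R\Gamma\big(\{\mathcal M_0\subset\mathcal M\},\ \mathcal G(\mathcal M_0)\otimes\mathcal L^d(\mathcal M/\mathcal M_0)\big).$$
Here $\mathcal M_0$ runs over the projective scheme of subsheaves of colength $d$, containing $s$ if there is one. By 1.2.1(ii), $\mathrm{Av}^{d+e}$ is a direct summand of $\mathrm{Av}^d\mathrm{Av}^e$.

**3.3.1. Lemma.** *Put $d=m(\nu+1)+1$. Let $\mathcal H$ be a complex on $B_t$ whose singular support lies in $Z_t\times\mathrm{Nilp}_m$ over the $N$-positive bundles. Then $(1\times\mathrm{Av}^d)\mathcal H$ vanishes over the $(N+d)$-positive bundles.*

*Proof.* Integrate $\mathcal H(\mathcal V_0)$ over the chains $\mathcal V_0\subset\dots\subset\mathcal V_d$ with $\mathcal V_i/\mathcal V_{i-1}$ of length one at $x_i$. This gives a complex $\mathcal H'$ on $B_t\times X^d$, which is $\mathfrak S_d$-equivariant through $\mathcal I^d$. If $\mathcal V_d$ is $(N+d)$-positive, then $\mathcal V_0$ is $N$-positive.

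By A.2 and B.1, a covector in $SS(\mathcal H')$ comes from a Higgs field that preserves a chain and is nilpotent on $\mathcal V_0$. Its components along $X^d$ are, up to sign, the eigenvalues on the successive quotients. These vanish, so
$$SS(\mathcal H')\subset Z_t\times\mathrm{Nilp}_m\times\{0\}.$$

We deduce that $\mathcal H'$ is lisse on every slice $\{b\}\times X^d$, following [AGKRRV 2020, Appendix E]. On a chart $Y$ of $B_t$, consider an irreducible perverse constituent. By purity of dimension, each component of its singular support is the product of a cone in $T^*Y$ with the zero section of $T^*X^d$. So its support is $Y'\times X^d$, and it is lisse on $Y''\times X^d$ for some dense smooth open $Y''\subset Y'$. By the Künneth formula for $\pi_1$, it is there an external product. By intermediate extension, it is everywhere an external product with lisse second factor.

The stalk of $(1\times\mathrm{Av}^d)\mathcal H$ at $b$ is
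$$R\Gamma(X^d,\mathcal F^{\boxtimes d}\otimes\mathcal H'_b)^{\mathfrak S_d}.$$
It suffices to show that this vanishes when $\mathcal H'_b$ is replaced by an irreducible equivariant subquotient $\mathcal B$ of one of its cohomology sheaves. By Clifford theory, $\mathcal B$ is induced from
$$\boxtimes_i\,(E_i^{\boxtimes d_i}\otimes\theta_i).$$
Here the $E_i$ are distinct irreducible local systems on $X$, and $\theta_i$ is a representation of $\mathfrak S_{d_i}$.

A torsion quotient of $\mathcal V_d$ supported at $x$ has at most $m$ Jordan blocks. The cohomology of a Springer fibre of type $\mu$ is $\mathrm{Ind}_{\mathfrak S_\mu}^{\mathfrak S_d}1$ [Hotta–Springer 1977]. So the stalk of $\mathcal B$ at $(x,\dots,x)$ involves only Young diagrams with at most $m$ rows. This property passes to restrictions to smaller symmetric groups.

If some $E_i$ is isomorphic to $E^\vee$ on $U$, then $\Delta=0$ and $r>m$. In that case $d_i\le m$, since otherwise the stalk would contain the regular representation of $\mathfrak S_{m+1}$. Let $\mathcal B'$ on $X^{d'}$ be induced from all the remaining factors. Then $d'\ge d-m>m\nu$.

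For each remaining $E_i$, the complex $R\Gamma(X,\mathcal F\otimes E_i)$ lies in degree $1$. It has dimension $\nu\operatorname{rk}E_i$, by the Grothendieck–Ogg–Shafarevich formula. So the group under study has a tensor factor isomorphic to
$$\big(\mathcal B'_{(x,\dots,x)}\otimes\mathrm{sgn}\otimes(\overline{\mathbf Q}_\ell^{\,\nu})^{\otimes d'}\big)^{\mathfrak S_{d'}}.$$
This is zero, because a diagram with at most $m$ rows and at most $\nu$ columns has fewer than $d'$ boxes. ∎

**3.3.2.** Write $\mathcal W_m^n$ for the part of index $n$. Unwinding 2.1.1 expresses it as an integral over flags $\mathcal M_1\subset\dots\subset\mathcal M_m\subset\mathcal M$ with graded pieces $\Omega^{m-1},\dots,\mathcal O$. The integrand is $\mathcal L^n(\mathcal M/\mathcal M_m)$ tensored with an Artin–Schreier sheaf that depends only on the flag in $\mathcal M_m$. Thus $\mathcal W^n_m=\mathrm{Av}^n\mathcal W^0_m$.

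The functor $\mathrm{Av}^n$ is composed of an external product, a smooth pull-back and a proper direct image. The correspondence respects the injectivity of $s$. Therefore
$$j_*\mathcal W_m^n=\mathrm{Av}^nj_*\mathcal W_m^0.$$

Let $R_t^n$ be the restriction of this complex to $B_t$, with no positivity condition, and put $A_t^e=(1\times\mathrm{Av}^e)R_t^0$. We claim that $R_t^n$ has a filtration with graded pieces
$$(\mathrm{Av}^a\times1)\,A_{t-a}^{n-a},\qquad0\le a\le\min(t,n).\tag{3.3.2.1}$$

To see this, stratify the subsheaves $\mathcal M_0\subset\mathcal V\oplus\mathcal T$ by the colength $a$ of $\mathcal T_0=\mathcal M_0\cap\mathcal T$ in $\mathcal T$. Fix $\mathcal T_0$ and the image $\mathcal V_0\subset\mathcal V$. The remaining choice is an element of $\mathrm{Hom}(\mathcal V_0,\mathcal T/\mathcal T_0)$.

The stack of extensions of $\mathcal V_0$ by $\mathcal T_0$ is the classifying stack of a vector group. So on the stratum, $j_*\mathcal W_m^0$ is pulled back from $R^0_{t-a}$. Moreover $\mathrm{Hom}(\mathcal V_0,\mathcal T/\mathcal T_0)$ is a torsor under $\mathrm{Hom}(\mathcal V,\mathcal T/\mathcal T_0)$ over the stack of extensions of $\mathcal V/\mathcal V_0$ by $\mathcal T/\mathcal T_0$. By 1.2.1(iii), integrating $\mathcal L^n$ over it gives $\mathcal L^a\boxtimes\mathcal L^{n-a}$. This proves the claim.

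Now work over the $(N+d)$-positive bundles. By 3.2.2(ii) and 3.3.1, the functor $1\times\mathrm{Av}^d$ kills every $R_t^n$ there. It commutes with $\mathrm{Av}^a\times1$. So (3.3.2.1) and induction on $t$ show that it kills every $A_t^e$. By the direct summand property, $A_t^e$ vanishes there for $e\ge d$.

In (3.3.2.1) we have $n-a\ge n-t=\deg\mathcal V-m(m-1)(g-1)$, which is at least $d$ for large $N$. Hence all the $R_t^n$ vanish over the $(N+d)$-positive bundles. The $B_t$ cover the complement of $\mathcal E_m^\circ$, so $j_!\mathcal W_m=j_*\mathcal W_m$ on that range. Theorem 2.1.3 is proved. ∎

## 4. The nilpotent cone of level Δ

In this section $\Delta\neq0$. The stack $\mathrm{Bun}_{r,\Delta}$ classifies rank $r$ bundles $\mathcal M$ with a nowhere vanishing map $\Omega^{r-1}|_\Delta\to\mathcal M|_\Delta$. Its covectors are the maps $\phi:\mathcal M\to\mathcal M\otimes\Omega(\Delta)$ whose polar part has image in the given line. The Hitchin map is
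$$h(\phi)=\delta\det(\xi-\phi)\ \in\ \delta\xi^r+\bigoplus_{i=1}^rH^0(\Omega^i(\Delta))\,\xi^{r-i}.$$
The nilpotent cone $\mathrm{Nilp}_{r,\Delta}$ is the scheme-theoretic fibre $h^{-1}(\sigma_0)$. In other words, its spectral curve is $\Sigma$.

The Hecke functor $\mathrm H$ takes values in complexes on $U\times\mathrm{Bun}_{r,\Delta}$. At $(x,\mathcal M_0)$ it integrates over the bundles $\mathcal M\supset\mathcal M_0$ with $\mathcal M/\mathcal M_0\simeq k(x)$, and shifts by $[r-1]$.

**4.1. Theorem.** *There is a perverse sheaf $\mathcal A$ on $\mathrm{Bun}_{r,\Delta}$, irreducible on each component, whose shifted pull-back is $\mathcal W_r$ over sufficiently positive bundles. On the whole stack,*
$$CC(\mathcal A)=[\mathrm{Nilp}_{r,\Delta}]\qquad\text{and}\qquad\mathrm H\mathcal A\simeq E\boxtimes\mathcal A.$$

In 4.2 and 4.3, $\mathcal M$ is locally free and $N$-positive. Restriction of $s$ to $\Delta$ is then a surjection of vector bundles $\mathrm{res}:\mathcal E_r\to\mathcal E_\Delta$, and $\mathrm{Bun}_{r,\Delta}$ is open in $\mathcal E_\Delta$.

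By Serre duality, a covector $P$ comes from $\mathcal E_\Delta$ exactly when $\delta:\Omega^r\to L$ extends to a map $w:\mathcal M'\to L$. This extension is unique, because $\mathrm{Hom}(\mathcal M,L)=0$. We then have $v-sw=\phi u$, where $\phi$ is the corresponding Higgs field with poles, and
$$h(\phi)=\det\begin{pmatrix}\xi u-v\\ w\end{pmatrix}.\tag{4.1.1}$$
This formula defines $h$ on all of $T^*\mathcal E_\Delta$.

**4.2. Lemma.** *As substacks of $T^*\mathcal E_r$, one has $\Lambda_r=\mathrm{res}^\circ h^{-1}(\sigma_1)$.*

*Proof.* Let $I$ be the ideal of maximal minors of $\xi u-v$. Both substacks lie in the open locus where $Q=Q(P)$ has finite support. For the second one, (4.1.1) shows that $\sigma_1\in I$, so the support of $Q$ is a complete subset of $\Sigma_1$, of degree at most $r$ over $X$.

Consider any family of pencils in this open locus. By the Hilbert–Burch theorem, the complex
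$$0\to\pi^*\Omega^{-1}\xrightarrow{\text{minors}}\pi^*(\mathcal M'\otimes\Omega^{-1})\to\pi^*\mathcal M$$
resolves $Q$, and its dual resolves a twist of $\mathcal O/I$. This holds on fibres, hence in the family. So $Q$ is flat over the base and has annihilator $I$.

The pencil can be reduced $r$ times, since a torsion section $s$ in positive rank would give $Q$ a quotient with one-dimensional support. The last pencil has a torsion target $\mathcal T$, and $s=0$ at each point by 2.2.4(ii). The surjection $\mathcal T\to\pi_*Q$ is therefore an isomorphism on fibres, hence an isomorphism, and $s=0$ in the family. Thus $\Lambda_r$ is defined by the condition $\sigma_1\in I$.

Locally on $X$, write $\xi u-v=(\xi-\phi_0,\,-s)$. The condition $\sigma_1\in I$ says that $\sigma_1$ is the determinant obtained by adding a row $(w_1,w_2)$ of polynomials in $\xi$. By the dual resolution, this row is unique modulo the other rows.

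Division by $\xi-\phi_0$ gives a unique representative with $w_1$ independent of $\xi$. Comparing the terms of degree at least $r$ then forces $w_2=\delta$. These rows glue to a map $w$ as in (4.1.1). The converse follows by expanding the determinant (4.1.1). ∎

**4.3.** *Descent and the cycle.* By 4.2, the stack $\Lambda_{r+1}$ lies over the subbundle $\mathcal E_\Delta^\vee\subset\mathcal E_r^\vee$, and so does its limit. By 2.1.3 with $m=r+1$, the perverse sheaf $\mathcal W_{r+1}$ is supported on this subbundle. By Fourier inversion, $j_!\mathcal W_r$ is the shifted pull-back of a perverse sheaf on $\mathcal E_\Delta$.

Let $\mathcal A$ be its restriction to the $N$-positive part of $\mathrm{Bun}_{r,\Delta}$. Then
$$CC(\mathcal A)=\lim[h^{-1}(\sigma_1)].$$

The groups $H^1(\Omega^i(\Delta))$ vanish for $1\le i\le r$; for $g=0$ this follows from $\nu\ge0$. So the target of $h$ has dimension
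$$r^2(g-1)+r\deg\Delta=\dim\mathrm{Bun}_{r,\Delta}.$$
On a smooth chart $Y$, the family $h^{-1}(\sigma_\lambda)$ is therefore cut out by $\dim Y$ equations in $T^*Y\times\mathbf A^1$. Its special fibre has dimension at most $\dim Y$ by B.2, so the family is flat along that fibre.

Hence $CC(\mathcal A)=[\mathrm{Nilp}_{r,\Delta}]$. In particular $\mathcal A$ is nonzero, and so irreducible, on each component of the $N$-positive part.

**4.4.** *The Hecke property.* We follow [FGV 2002, §8]. For $(\mathcal M_0,s)\in\mathcal E_m^\circ$ and $x\in U$, let $\mathrm{Res}$ denote $!$-integration over the stack of extensions $0\to\mathcal M_0\to\mathcal M\to k(x)\to0$. We claim that
$$\mathrm{Res}\,\mathcal W_m\simeq E\boxtimes\mathcal W_m[-m].$$

Passing to the quotient by the section makes the stack of extensions in rank $m+1$ a torsor, under the line $\mathrm{Ext}^1(k(x),\Omega^m)$, over the one in rank $m$. With 1.2.1(iii), this gives the claim for $\mathcal W_1$. In the Fourier integral defining $\mathcal W_{m+1}$, integration along this line forces $s$ to lie in $\mathcal M_0$ and shifts by $[-2]$. The normalizing shift increases by $1$. The claim follows by induction.

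Now take $m=r$, with $\mathcal M_0$ locally free and $N$-positive, and with $s$ not vanishing at $x$ or on $\Delta$. The extensions form a vector bundle $V$ of rank $r$ over the stack of these data. The map $V\to\mathcal E_r^\circ$ is smooth of relative dimension $r$, since $\mathcal M_0/s$ is locally free at $x$. So the pull-back $\mathcal K$ of $\mathcal W_r[r]$ is perverse and $\mathbf G_m$-equivariant.

We use the notation of 3.1. By the contraction principle, $i^!\mathcal K$ is the $!$-direct image of $\mathcal K$. This is $E\boxtimes\mathcal W_r$, which lies in perverse degree $1$. By cleanness, the dual of $\mathcal K$ is the analogous complex for $E^\vee$. So $i^*\mathcal K$ lies in perverse degree $-1$.

Thus $i^*\jmath_*\jmath^*\mathcal K$ lies in perverse degrees $-1$ and $0$, and its cohomology in degree $0$ is $E[1]\boxtimes\mathcal W_r$. Write $\jmath^*\mathcal K=\gamma^*\mathcal G[1]$. Looking at the extreme degrees in (3.1.1.1), we find that $\rho_*\mathcal G$ is perverse and equals $E[1]\boxtimes\mathcal W_r$.

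This is the pull-back of the required isomorphism $\mathrm H\mathcal A\simeq E\boxtimes\mathcal A$. It descends, because pull-back along a smooth surjection with connected fibres is fully faithful on perverse sheaves.

**4.5.** *Removing positivity.* Fix $x\in U$, and let $T$ be the automorphism $\mathcal M\mapsto\mathcal M(x)$. By Springer theory, $T^*$ is a direct summand of the $r$-th iterate of $\mathrm H$ at $x$ [FGV 2002, proof of 1.5]. So $T^*\mathcal A$ is a summand of $E_x^{\otimes r}\otimes\mathcal A$. Irreducibility gives $T^*\mathcal A\simeq\mathcal A$ on the $N$-positive part.

The sheaves $(T^a)^*\mathcal A$ on the $(N-a)$-positive parts therefore glue to a sheaf on all of $\mathrm{Bun}_{r,\Delta}$. Since $T$ preserves $\mathrm{Nilp}_{r,\Delta}$, the formula for the cycle holds everywhere. Since $T$ commutes with $\mathrm H$, the Hecke isomorphism exists on each of these open sets. These isomorphisms are unique up to scalars on each component, so they can be made compatible. Theorem 4.1 is proved. ∎

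## Appendix A. Characteristic cycles: reminders

**A.1.** Let $\mathcal G$ be a constructible complex on a smooth variety $Y$. We use the following results of [Beilinson 2016], [Saito 2017a] and [Saito 2017b].

- The cone $SS(\mathcal G)$ has pure dimension $\dim Y$. It is the union of the singular supports of the perverse constituents of $\mathcal G$. It lies in the zero section exactly when $\mathcal G$ is lisse.
- The cycle $CC(\mathcal G)$ is additive in $\mathcal G$. If $\mathcal G$ is perverse, it is effective with support $SS(\mathcal G)$.
- Both commute with external products. For $f$ smooth of relative dimension $d$, they take $f^*[d]$ to the pull-back $f^\circ$ of covectors.
- At an isolated characteristic point $y$ of a function $f$, one has $-\operatorname{dimtot}\Phi_f(\mathcal G)_y=(CC(\mathcal G),df)_y$.

These results, and A.2, extend to $\overline{\mathbf Q}_\ell$-coefficients by [UYZ 2020] and [Barrett 2023, §1.5], which provides an integral model with the same singular support.

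On a smooth stack $\mathcal Y$ one works on smooth charts $Y$. Comparing the two pull-backs to $Y\times_{\mathcal Y}Y$ shows that $SS$ and $CC$ descend to $T^*\mathcal Y$.

**A.2.** Let $f:Y\to Y'$ be a proper map of smooth varieties. The correspondence
$$T^*Y\leftarrow Y\times_{Y'}T^*Y'\to T^*Y'$$
defines an operation $f_\circ$ on closed subsets. By refined pull-back and direct image, it also defines an operation $f_!$ on cycle classes. One has $SS(f_*\mathcal G)\subset f_\circ SS(\mathcal G)$.

In characteristic $p$, the main theorem of [Abe 2022] states that
$$CC(f_*\mathcal G)=f_!CC(\mathcal G)\quad\text{in}\quad\mathrm{CH}_{\dim Y'}(f_\circ SS(\mathcal G))[1/p].$$
We use it only when $\dim f_\circ SS(\mathcal G)\le\dim Y'$, where it is an equality of cycles. For projective $Y$ and $Y'$, that case is [Saito 2021, 2.2.5].

**A.3. Lemma.** *Suppose that $\dim f_\circ SS(\mathcal G)\le\dim Y'$ and that $CC(\mathcal G)=\lim\Lambda$ with $\Lambda$ effective. Then $CC(f_*\mathcal G)=\lim f_!\Lambda$.*

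*Proof.* Let $\tilde\Lambda$ be the closure in $T^*Y\times\mathbf A^1$ of the family $\lambda\Lambda$. By effectivity, its special fibre lies in $SS(\mathcal G)$. So the special fibre of $f_\circ|\tilde\Lambda|$ has dimension at most $\dim Y'$, and by homogeneity so have the other fibres.

Thus $f_!\tilde\Lambda$ is a cycle with no component over $\lambda=0$, and it is the closure of the family $\lambda f_!\Lambda$. Intersection with $\lambda=0$ commutes with $f_!$ [Fulton 1998, 6.2 and 6.4]. Now apply A.2. ∎

## Appendix B. Higgs fields: reminders

**B.1.** By Serre duality, a covector at $\mathcal M\in\mathrm{Coh}_m$ is a Higgs field $\mathcal M\to\mathcal M\otimes\Omega$. Equivalently, it is a sheaf on $S$ with direct image $\mathcal M$.

On the stack of extensions $0\to\mathcal M_1\to\mathcal M\to\mathcal M_2\to0$, the tangent vectors that fix $\mathcal M_1$ and $\mathcal M_2$ come from $\mathrm{Ext}^1(\mathcal M_2,\mathcal M_1)$. A Higgs field on $\mathcal M$ kills them exactly when it preserves $\mathcal M_1$. By additivity of the trace, it then has the same pull-back as the pair of induced fields.

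**B.2.** For an effective divisor $D$, define $\mathrm{Nilp}_{m,D}\subset T^*\mathrm{Bun}_{m,D}$ as in §4, omitting $D$ when it is zero. In every characteristic,
$$\dim\mathrm{Nilp}_{m,D}\le\dim\mathrm{Bun}_{m,D}.$$
We adapt the isotropy argument of [Ginzburg 2001].

Let $Y$ be a chart, and let $Z\subset T^*Y$ be a smooth irreducible subvariety of the nilpotent cone. After shrinking $Z$, the kernels of the powers of $\phi$ form a flag of subbundles on $X\times Z$.

The group of $\mathcal O_D$-points of the corresponding parabolic has finitely many orbits on $\mathcal O_D^m$, since this is already true of the diagonal matrices. Its stabilizers are open in affine spaces, hence smooth. Shrink $Z$ so that the level structure stays in one orbit.

A first order deformation along $Z$ of the bundle, flag and level structure is then locally trivial on $X$. So its class is represented by a cocycle of endomorphisms that preserve the flag and kill the level structure. Their products with $\phi$ have trace zero. Thus the Liouville form vanishes on $Z$. So does its differential, the symplectic form, and therefore $\dim Z\le\dim Y$.
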